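\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\renewcommand{\phi}{\varphi}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Small cancellation and quasi-isometries between\\ Kazhdan groups and a-T-menable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an infinite group with Kazhdan's property (T) that is bi-Lipschitz equivalent to a group acting properly on a CAT(0) cube complex. In particular, an infinite Kazhdan group can be quasi-isometric to a group with the Haagerup property. The two groups are small cancellation quotients of the same free product, and the equivalence is obtained by applying a suitable automorphism on each coset of the free factors.
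\end{abstract}

\tableofcontents

\section{Introduction}

Property (T) and the Haagerup property describe opposite kinds of behavior. A countable group has the former if each of its isometric actions on a Hilbert space fixes a point. It has the latter, and is then also called \emph{a-T-menable}, if one such action is proper. (In this paper, \emph{proper} always means metrically proper.) Only finite groups have both properties, and each of the two is invariant under measure equivalence; see \cite{BHV,CCJJV,Fur}. Neither is invariant under quasi-isometry.

\begin{thm}[Gersten, Raghunathan; Carette]\label{Thm:old}
\leavevmode
\begin{enumerate}
\item[(a)] There is a group with property (T) that is quasi-isometric to a group without property (T); see \cite[Section 3.6]{BHV}.
\item[(b)] There is a group with the Haagerup property that is quasi-isometric to a group without the Haagerup property \cite{Car}.
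\end{enumerate}
\end{thm}

The groups in (a) are $\Gamma\times\ZZ$ and a central extension of $\Gamma$, where $\Gamma$ is an infinite Kazhdan group, so neither is a-T-menable. The groups in (b) act non-trivially on trees, so neither has property (T). Fournier-Facio and Genevois \cite{FG} showed that the existence of a proper action on a CAT(0) cube complex, which implies the Haagerup property, is not a quasi-isometry invariant either. Their examples are central extensions of cubulated groups and again do not have property (T). These results leave the following possibility undecided.

\begin{prob}\label{Q}
Can an infinite group with property (T) be quasi-isometric to a group with the Haagerup property?
\end{prob}

We answer this question in the affirmative.

\begin{thm}\label{main1}
There exist infinite finitely generated groups $G$ and $G'$ such that
\begin{enumerate}
\item[(a)] $G$ has property (T);
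\item[(b)] $G'$ acts on a CAT(0) cube complex, and the orbit maps are quasi-isometric embeddings for the combinatorial metric; in particular, $G'$ has the Haagerup property;
\item[(c)] there is a bi-Lipschitz bijection $G\to G'$.
\end{enumerate}
\end{thm}

The construction leaves room for prescribed subgroups, subject only to the obvious restriction.

\begin{thm}\label{main2}
Let $H$ be a finitely generated group acting properly on a CAT(0) cube complex. Then $H$ embeds in two bi-Lipschitz equivalent finitely generated groups, one of which has property (T), while the other acts properly on a CAT(0) cube complex.
\end{thm}

\begin{rem}
Niblo, Sageev, and Wise asked whether a Kazhdan group can be quasi-isometric to a group acting properly \emph{and cocompactly} on a CAT(0) cube complex; see \cite[Question 1.5]{FG}. Theorem \ref{main1} settles this question with cocompactness omitted. Our presentations are infinite, and we do not settle the cocompact version, or Question \ref{Q} for finitely presented groups.
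\end{rem}

Paulin's theorem says that a hyperbolic Kazhdan group has finite outer automorphism group. Chifan, Ioana, Osin, and Sun \cite{CIOS} used small cancellation theory to show that this rigidity disappears for acylindrically hyperbolic Kazhdan groups, whose outer automorphism groups can be arbitrary countable groups. Our groups are $C(7)$ quotients of free products of infinite groups, so they are acylindrically hyperbolic by the work of Gruber and Sisto \cite{GS}. Thus Theorem \ref{main1} exhibits a geometric kind of flexibility in the same class. Unlike in Theorem \ref{Thm:old} (a), it does not come from a central subgroup.

Here is the idea of the proof. We define quotients $G_c$, $c\in\ZZ$, of a free product of two free abelian groups. Each factor contains a group of integer matrices. Every relator consists of a \emph{head}, made of many matrices of rank one, and a \emph{tail}, made of far fewer matrices of large rank. In any unitary representation, a tail matrix moves a vector, on average, not much more than a head matrix does. In $G_0$, the relations therefore say that a long random walk stays close to its starting point, and this yields property (T). The relators of $G_c$ differ from those of $G_0$ by offsets of size $c$ in the tails. For large $c$, the tails outweigh the heads in the word metric, and $G_c$ acquires a proper wall structure.

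To compare $G_0$ with $G_c$, we apply a transvection on each coset of the free factors. Transvections move a matrix of rank one in only one direction, but move a tail matrix in many directions. Hence a short tail can record all the changes made in a long head, and we can make the set of relators closed under such changes without losing small cancellation. Finally, the offsets can be pushed to infinity while the transvections stay uniformly bounded.

Several ingredients go back to earlier work. Deducing property (T) by comparing many steps of a random walk with one step is due to Gromov \cite{Gro} and Silberman \cite{Sil}. Walls obtained by pairing opposite points of relators were introduced by Wise \cite{Wis}. They were applied to infinite presentations by Arzhantseva and Osajda \cite{AO}, and to free products by Martin and Steenbock \cite{MS}. Pushing an obstruction to infinity by bounded corrections is the mechanism behind Theorem \ref{Thm:old} (a) and the work of Block and Weinberger \cite{BW}.

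Section \ref{Sec:prelim} collects the facts about small cancellation complexes that we need. Section \ref{Sec:walls} gives a criterion for the existence of a proper wall structure. In Section \ref{Sec:groups}, we define the groups $G_c$ and prove Theorems \ref{main1} and \ref{main2}.

\section{Preliminaries}\label{Sec:prelim}

\subsection{Small cancellation over free products}\label{Sec:sc}

Let $F=A_1\ast A_2$. Let $\mathcal R$ be a non-empty set of words $a_1\ldots a_k$ of even length, whose \emph{syllables} $a_j$ are non-trivial elements taken alternately from $A_1$ and $A_2$. A \emph{block} is a sequence of consecutive syllables of a cyclic word $R^{\pm1}$, $R\in\mathcal R$. A block is \emph{repeated} if it has two occurrences that differ in the relator, the sign, or the position. The empty block counts as repeated.

We say that $\mathcal R$ satisfies $C(p)$ if, whenever deleting $j\ge1$ syllables from a cyclic word $R\in\mathcal R$ leaves only repeated blocks, we have $j\ge p$. In Sections \ref{Sec:prelim} and \ref{Sec:walls}, we assume that $\mathcal R$ satisfies $C(20)$ and set $G=F/\ncl{\mathcal R}$. It is a standard consequence of $C(6)$ that $A_1$ and $A_2$ embed in $G$; see \cite[Chapter V, Section 9]{LS} and \cite[Section 2]{GS}.

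Consider the graph with vertex set $G/A_1\sqcup G/A_2$ and edge set $G$, where the edge $g$ joins $gA_1$ to $gA_2$. If a path passes through a vertex from an edge $g$ to an edge $g'$, its \emph{turn} at this vertex is $g^{-1}g'\in A_1\cup A_2$. A path is \emph{reduced} if its turns at all interior vertices are non-trivial. For every $g\in G$ and $a_1\ldots a_k\in\mathcal R$, attach a $2$-cell along the cycle with edges $g, ga_1,\ldots,ga_1\cdots a_{k-1}$. We call the resulting complex $X$ the \emph{coset complex}. Its $1$-skeleton is the quotient of the Bass--Serre tree of $F$ by the free action of $\ncl{\mathcal R}$, so $X$ is simply connected.

The word \emph{cell} will mean a closed $2$-cell. The vertices of a cell correspond to the syllables of its relator. An \emph{arc} of a cell is a subpath of its boundary cycle. An arc is a \emph{piece} if its interior turns form a repeated block. Since $G$ acts freely on edges, a path that is an arc in two different ways is a piece. By $C(20)$, the boundary of a cell cannot be covered by fewer than $20$ pieces. An arc is \emph{long} if the complementary arc is covered by three pieces. Thus a long arc cannot be covered by fewer than $17$ pieces.

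We use Greendlinger's lemma in the following form; see \cite[Theorem 9.4]{MW}. The path is not required to be reduced at its base point, since a reduced diagram other than a point or a single cell has at least two shells or spurs.

\begin{lem}\label{Lem:G}
Every reduced path of positive length in $X$ whose endpoints coincide contains a long arc of some cell.
\end{lem}

The remaining lemmas of this subsection and the next are essentially known; compare \cite[Sections 6 and 7]{OP}. We include proofs because $X$ is not locally finite.

\begin{lem}\label{Lem:cells}
The boundary of every cell is a simple cycle. The intersection of two distinct cells is empty, a vertex, or a piece.
\end{lem}

\begin{proof}
Suppose that the boundary of a cell $\sigma$ splits into two closed paths. Each contains a long arc. This arc is not a piece, so it is an arc of $\sigma$ in the given position. Hence each of the two paths is covered by three pieces, which is impossible.

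Now suppose that $\sigma\cap\tau$ is disconnected. Then $\sigma$ has at least two arcs meeting $\tau$ exactly in their endpoints. For one of them, say $\alpha$, the complementary arc is not covered by four pieces. The endpoints of $\alpha$ cut $\partial\tau$ into two arcs, one of which, say $\beta$, is not long. The closed path $\alpha\beta$ is reduced. An arc of $\tau$ in this path lies in $\beta$; an arc of $\sigma$ lies in $\alpha$ extended by one piece; an arc of any other cell is covered by two pieces. None of these is long, contradicting Lemma \ref{Lem:G}.
\end{proof}

\subsection{Generations of cells}

A \emph{ring} is a cyclic sequence of at least three distinct cells such that two members meet if and only if they are consecutive, and no three members have a common vertex.

\begin{lem}\label{Lem:ring}
For every ring, some cell meets at least seven of its members.
\end{lem}

\begin{proof}
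Let $\tau_1,\ldots,\tau_k$ be a ring. The sets $Q_i=\tau_i\cap\tau_{i+1}$ are pairwise disjoint. Of the two arcs of $\tau_i$ connecting $Q_{i-1}$ to $Q_i$, discard one that is not covered by three pieces and keep the other. Joining the kept arcs inside the sets $Q_i$, we obtain a simple closed path that is a concatenation of $k$ arcs, one from each $\tau_i$. It uses no edge of a discarded arc, so it contains no long arc of any $\tau_i$. By Lemma \ref{Lem:G}, it contains a long arc of another cell. That arc is a concatenation of pieces, at most one from each $\tau_i$, and there must be at least $17$ of them.
\end{proof}

Fix a cell $\sigma_0$. The \emph{generation} of a cell $\sigma$ is the least $r$ for which there is a chain of cells $\sigma_0,\sigma_1,\ldots,\sigma_r=\sigma$ with consecutive members meeting. It is finite, since every edge lies in a cell. If $\sigma$ has generation $r\ge 1$, its \emph{parents} are the cells of generation $r-1$ that meet it.

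\begin{lem}\label{Lem:gen}
Let $\sigma$ be a cell of generation $r\ge1$.
\begin{enumerate}
\item[(a)] Some vertex of $\sigma$ belongs to all parents of $\sigma$.
\item[(b)] If another cell $\sigma'$ of generation $r$ meets $\sigma$, then $\sigma\cap\sigma'$ meets a parent of $\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{Lem:ring}, no ring has exactly three members, so three pairwise intersecting cells have a common vertex. The cells meeting a given cell belong to at most three generations. Hence the same lemma excludes rings with at most two members in each generation.

Given distinct cells $\tau,\tau'$ of generation $r-1$, follow a sequence of parents from each of them down to $\sigma_0$. Let $C(\tau,\tau')$ be a shortest chain from $\tau$ to $\tau'$ made of cells from these two sequences. Its inner members have generation at most $r-2$.

If $\tau$ and $\tau'$ were disjoint parents of $\sigma$, then $C(\tau,\tau')$ and $\sigma$ would form an excluded ring. So the parents meet pairwise, and therefore so do their intersections with $\sigma$. These intersections lie in a proper arc of $\sigma$, being covered by three pieces. Pairwise intersecting subintervals of an arc have a common point, which gives (a).

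For (b), choose parents $\tau$ of $\sigma$ and $\tau'$ of $\sigma'$. If $\tau\cap\sigma'=\tau'\cap\sigma=\emptyset$, then $C(\tau,\tau')$, $\sigma'$, and $\sigma$ form an excluded ring. So $\sigma$ and $\sigma'$ have a common parent, and the three cells have a common vertex.
\end{proof}

\subsection{Wall structures}\label{Sec:ws}

A \emph{wall structure} on a group $A$ is an $A$-set, whose elements are called \emph{walls}, with an equivariant assignment of a partition of $A$ into two (possibly empty) parts to each wall. We require that the number $|a|$ of walls separating $1$ from $a$ be finite for all $a\in A$. Then $|a^{-1}|=|a|$ and $|ab|\le|a|+|b|$. The structure is \emph{proper} if the sets $\{a: |a|\le r\}$ are finite.

An action on a CAT(0) cube complex gives a wall structure, obtained by pulling back the hyperplanes under an orbit map. Conversely, every wall structure gives an action on a CAT(0) cube complex with a vertex $o$ such that the combinatorial distance from $o$ to $ao$ is $|a|$; see \cite{CN,HW}. A group with a proper wall structure has the Haagerup property \cite{CCJJV}.

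\section{Walls in small cancellation quotients}\label{Sec:walls}

We keep the notation of Section \ref{Sec:sc}. Suppose that $A_1$ and $A_2$ carry proper wall structures such that $|a|\ge1$ for $a\ne1$. The formula
$$
d(g,g')=\min\Big\{\sum_{j}|a_j| \;:\; g^{-1}g'=a_1\cdots a_k,\ a_j\in A_1\cup A_2\Big\}
$$
defines a left-invariant metric on $G$ with finite balls.

The \emph{weight} of a vertex of a cell $\sigma$ is $|a|$, where $a$ is the corresponding syllable. We write $|\sigma|$ for the sum of the weights of all vertices of $\sigma$. The \emph{weight} of an arc of $\sigma$ is the sum over all its vertices, and its \emph{inner weight} is the sum over its interior vertices.

The next result is a version of the main theorem of \cite{AO} for free products, and the final count in its proof follows the strategy of that paper. It does not require a metric small cancellation condition with respect to the number of syllables.

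\begin{prop}\label{Prop:walls}
Suppose that every piece of every cell $\sigma$ has weight at most $0.01|\sigma|$. Then $G$ has a wall structure in which the number of walls separating $g$ from $g'$ lies between $d(g,g')$ and $2d(g,g')$.
\end{prop}

\subsection{Construction of the walls}

Replace every wall of $A_1$ and $A_2$ by two copies. This doubles $d$ and all weights, preserves the hypothesis, and makes every $|\sigma|$ even. With the new normalization, we have to prove the bounds $d/2$ and $d$.

By translation, each vertex $gA_i$ of $X$ carries its own copy of the walls of $A_i$, which partition the edges at this vertex. We call them \emph{local walls}. A path \emph{crosses} a local wall when it passes through the corresponding vertex along two edges separated by that wall. The boundary of a cell $\sigma$ crosses exactly $|\sigma|$ local walls, each once. Arrange them at unit spacing on a circle of length $|\sigma|$, vertex by vertex in the cyclic order. The order at each vertex is chosen $G$-equivariantly, which is possible since $G$ acts freely on cells. Each of these local walls then has an \emph{opposite} one in $\sigma$.

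Consider the equivalence relation on local walls generated by opposition, and let $W$ be a class. The parity of the number of crossings of $W$ by a path does not change when two successive turns at the same vertex are merged, and it is even for the boundary of a cell. So it depends only on the first and last edges of the path, and $W$ defines a partition of $G$. At most $d(g,g')$ classes separate $g$ from $g'$. Thus the classes form a wall structure on $G$, and it remains to prove the lower bound.

\subsection{Walls crossing a geodesic}

Fix $g\ne g'$ and a factorization realizing $d(g,g')$ with the least number of factors. It defines a reduced path $\gamma$ with first edge $g$ and last edge $g'$.

\begin{lem}\label{Lem:geod}
An arc of a cell $\sigma$ contained in $\gamma$ has inner weight at most $|\sigma|/2$. The path $\gamma$ is simple, and $I_\sigma=\gamma\cap\sigma$ is empty or connected for every cell $\sigma$.
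\end{lem}

\begin{proof}
If the first claim failed, we could shorten the factorization using the remaining syllables of the relator. A long arc of a cell $\tau$ has inner weight at least $0.97|\tau|$. So $\gamma$ contains no long arc and is simple by Lemma \ref{Lem:G}.

If $I_\sigma$ is disconnected, a subpath $\alpha$ of $\gamma$ meets $\sigma$ exactly in its endpoints. Close it up by an arc $\beta$ of $\sigma$ of inner weight at most $|\sigma|/2$. An arc of $\sigma$ in $\alpha\beta$ lies in $\beta$. An arc of a cell $\tau\ne\sigma$ in $\alpha\beta$ is covered by a subpath of $\gamma$ and a piece, so its inner weight is at most $0.51|\tau|$. This contradicts Lemma \ref{Lem:G}.
\end{proof}

Thus $\gamma$ crosses $d(g,g')$ distinct local walls. Call such a wall \emph{bad} if it is equivalent to another one of them, and \emph{good} otherwise. The classes of the good walls are distinct and separate $g$ from $g'$.

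For a cell $\sigma$, let $J_\sigma$ be the set of local walls crossed by $\partial\sigma$ at the vertices of $I_\sigma$. It is an interval on the circle of $\sigma$ and has at most $0.52|\sigma|$ elements.

\begin{lem}\label{Lem:bad}
For every bad wall $h$, there is a cell $\sigma$ such that $h\in J_\sigma$ and the wall opposite to $h$ is within distance $0.04|\sigma|$ of $J_\sigma$ on the circle of $\sigma$.
\end{lem}

\begin{proof}
Take a shortest sequence $h=h_0,h_1,\ldots,h_k$ such that $h_k\ne h$ is crossed by $\gamma$, and $h_{i-1},h_i$ are opposite in a cell $\sigma_i$. By minimality, $\sigma_i\ne\sigma_{i+1}$. We show that $\sigma=\sigma_1$ works. This is clear if $k=1$, so let $k\ge2$ and suppose the contrary.

Set $Q_i=\sigma_i\cap\sigma_{i+1}$ for $i<k$, and let $Q_k$ be the vertex carrying $h_k$. The wall $h_1$ is carried by $Q_1$, whose weight in $\sigma_1$ is at most $0.01|\sigma_1|$. By our assumption, $Q_1$ is disjoint from $I_{\sigma_1}$, and both arcs of $\sigma_1$ connecting these sets have inner weight greater than $0.03|\sigma_1|$. Let $\beta_1$ be one of them, directed towards $Q_1$.

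For $i\ge2$, let $\beta_i$ start at the end of $\beta_{i-1}$ and follow $\partial\sigma_i$, in either direction, until it first reaches $Q_i$. Since $Q_{i-1}$ and $Q_i$ carry opposite walls of $\sigma_i$, the weight of $\beta_i$ lies between $0.48|\sigma_i|$ and $0.52|\sigma_i|$. In particular, none of $\beta_1,\ldots,\beta_k$ is a piece. Let $\beta_0$ be the path along $\gamma$ from $Q_k$ to the origin of $\beta_1$. The closed path $\beta_0\beta_1\ldots\beta_k$ is reduced, because the first edge of $\beta_1$ is not in $\gamma$ and the last edge of $\beta_i$ is not in $\sigma_{i+1}$. So it contains a long arc $\alpha$ of some cell $\tau$.

If $\alpha$ contains all of $\beta_i$ for some $i\ge1$, then $\tau=\sigma_i$. The part of $\alpha$ in $\beta_i$ is a piece whenever $\tau\ne\sigma_i$. There are three cases.
\begin{enumerate}
\item[(1)] The arc $\alpha$ has no edge in $\beta_0$. Then it is covered by two pieces and at most one $\beta_i$ with $\sigma_i=\tau$. Its weight is at most $0.54|\tau|$.
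\item[(2)] The arc $\alpha$ has an edge in $\beta_0$, and $\tau\ne\sigma_1$. Then it lies in $\beta_0\beta_1$, and its inner weight is at most $0.51|\tau|$.
\item[(3)] The arc $\alpha$ has an edge in $\beta_0$, and $\tau=\sigma_1$. Then it lies in $I_{\sigma_1}\cup\beta_1\cup Q_1$. It misses the interior of the second arc connecting $I_{\sigma_1}$ to $Q_1$, so its inner weight is less than $0.97|\tau|$.
\end{enumerate}
In each case $\alpha$ is not long, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:walls}]
Call a cell $\sigma$ \emph{close} if $J_\sigma$ has at least $0.46|\sigma|$ elements. The \emph{margin} of a close cell consists of the first and the last $\lfloor0.06|\sigma|\rfloor$ elements of $J_\sigma$. The other elements form its \emph{core}. If $h$ and $\sigma$ are as in Lemma \ref{Lem:bad}, some element of $J_\sigma$ is at distance at least $0.46|\sigma|$ from $h$. Hence every bad wall lies in the margin of a close cell.

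Each vertex of $\sigma$ has weight at most $0.01|\sigma|$. So the core of a close cell $\sigma$ is carried by interior vertices of $I_\sigma$, and is therefore crossed by $\gamma$. Let $\tau\ne\sigma$ be another close cell. The interval $I_\tau$ is too heavy to lie in $\sigma\cap\tau$. Thus $I_\sigma\cap I_\tau$ is either empty or an end segment of $I_\sigma$ of weight at most $0.01|\sigma|$. It follows that the core of $\sigma$ is disjoint from $J_\tau$.

Consequently, the cores are pairwise disjoint and consist of good walls. The core of $\sigma$ has at least $0.34|\sigma|$ elements, and its margin has at most $0.12|\sigma|$. So there are at least as many good walls as bad ones, and at least $d(g,g')/2$ classes separate $g$ from $g'$.
\end{proof}

\section{Bi-Lipschitz deformations of a property (T) group}\label{Sec:groups}

\subsection{Auxiliary groups and matrices}

Let $H$ be a finitely generated group with a proper wall structure. Adding the partitions $\{h\}\sqcup(H\setminus\{h\})$ as walls, we can assume that $|h|\ge1$ for $h\ne1$. Set
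$$
P=9\cdot301,\qquad N=40P^2+5,\qquad \kappa=N+1,\qquad \Lambda=\ZZ^{N+1}.
$$
Both $P$ and $N$ are odd. Fix a finite generating set $\Sigma$ of $\Lambda\times H$ containing the identity. Let $n=\kappa^2m$, where $m>N$ is so large that
\begin{equation}\label{Eq:m}
N^3\,2^{1-m}\le1\qquad\text{and}\qquad (m-1)!\ge P\big(\#\Sigma\cdot3^{m+n}\big)^N.
\end{equation}
This is possible because the last expression grows only exponentially in $m$.

Let $B$ be the additive group of integer $m\times n$ matrices, with rows indexed by $0,\ldots,m-1$ and columns by $\ZZ/n\ZZ$. We write $\|\cdot\|_1$ for the sum of the absolute values of the entries of a vector or a matrix. Our free factors will be copies of
$$
A=B\times\Lambda\times H.
$$
The coordinate walls of $B\times\Lambda$ and the walls of $H$ form a proper wall structure on $A$, with $|(b,t,h)|=\|b\|_1+\|t\|_1+|h|$.

Let $\pr\colon\ZZ^m\to\Lambda$ be the projection to the coordinates $0,\ldots,N$. The group $\ZZ^n$ acts on $A$ by the automorphisms
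$$
\alpha_q(b,t,h)=(b,\ t+\pr(bq),\ h),\qquad q\in\ZZ^n.
$$

We use two kinds of matrices. A \emph{head matrix} is a non-zero matrix $xy^{\mathsf T}$, where $x\in\{-1,0,1\}^m$ and $y\in\{-1,0,1\}^n$. We fix one such factorization for each head matrix. Let $\mu$ be the distribution of $xy^{\mathsf T}$ when the entries of $x$ and $y$ are independent and equal $0,1,-1$ with probabilities $\frac12,\frac14,\frac14$. The support of $\mu$ consists of $0$ and the head matrices, and it generates $B$. Note that $\mu(0)\le2^{1-m}$.

A \emph{pattern} is an injection $f\colon\{0,\ldots,m-1\}\to\ZZ/n\ZZ$ with $f(0)=0$. Let $\Omega$ be the set of pairs $\omega=(\e,l)$, where $\e\in\{\pm1\}^m$, $\e_0=1$, and $l\in\ZZ/n\ZZ$. A \emph{tail matrix} is a matrix
$$
w(f,\omega)=\kappa\sum_{i=0}^{m-1}\e_i\,E_{i,\,f(i)+l},
$$
where the $E_{ij}$ are the matrix units. It has rank $m$ and determines $f$ and $\omega$. Its negative is not a tail matrix.

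\begin{lem}\label{Lem:energy}
Let $\pi$ be a unitary representation of $B$. Then the operator $\sum_b\mu(b)\pi(b)$ is positive. For every pattern $f$ and every vector $\xi$,
$$
\frac1{\#\Omega}\sum_{\omega\in\Omega}\|\pi(w(f,\omega))\xi-\xi\|^2\le20\sum_{b\in B}\mu(b)\,\|\pi(b)\xi-\xi\|^2 .
$$
\end{lem}

\begin{proof}
By the spectral theorem, it suffices to consider a character $b\mapsto\exp(2\pi\mathrm i\langle\theta,b\rangle)$, where $\theta$ is a real matrix with entries in $[-\frac12,\frac12]$. Let $\theta_i$ denote the rows of $\theta$, and let $r=\max_i\sum_j\theta_{ij}^2$, the maximum being attained at $i=i_0$. Averaging over $x$ gives
$$
\widehat\mu(\theta)=\EE_y\prod_i\cos^2\big(\pi\langle\theta_i,y\rangle\big)\ge0 .
$$
We keep only the factor $i=i_0$ and use $\cos^2(\pi t)\le e^{-4t^2}$ for $|t|\le\frac12$ to obtain
$$
1-\widehat\mu(\theta)\ge\EE_y\sin^2\big(\pi\langle\theta_{i_0},y\rangle\big)=\frac12\Big(1-\prod_j\cos^2(\pi\theta_{i_0j})\Big)\ge\frac{1-e^{-4r}}2\ge\min\Big\{\frac14,\ r\Big\}.
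$$
On the other hand, averaging over $\e$ and then over $l$ gives
$$
\EE_\omega\langle\theta,w(f,\omega)\rangle^2=\frac{\kappa^2}n\sum_{i,j}\theta_{ij}^2\le\frac{\kappa^2mr}n=r.
$$
Therefore $\EE_\omega\big(1-\cos2\pi\langle\theta,w(f,\omega)\rangle\big)\le\min\{2,\,2\pi^2r\}\le20\,(1-\widehat\mu(\theta))$.
\end{proof}

\subsection{The groups $G_c$}

Let $F=A_1\ast A_2$, where $A_1,A_2$ are copies of $A$, and let $B_i\le A_i$ be the copies of $B$. In the relators below, the syllables are taken alternately from $A_1$ and $A_2$, starting with $A_1$.

A \emph{head} is a word
$$
u=(x_1y_1^{\mathsf T},t_1,h_1)\ldots(x_Ny_N^{\mathsf T},t_N,h_N),
$$
where each $x_iy_i^{\mathsf T}$ is a head matrix and $(t_i,h_i)\in\Sigma$. By (\ref{Eq:m}), we can choose pairwise distinct patterns $f_{u,j}$, one for each head $u$ and each $j\in\{1,\ldots,P\}$.

A \emph{type} is a pair $\iota=(u,\omega)$ consisting of a head and an element of $\Omega$. When the type is understood, we write $w_j=w(f_{u,j},\omega)$. For $s\in\ZZ^N$ and $z=(z_1,\ldots,z_P)\in\Lambda^P$, let
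$$
R(\iota,s,z)=\prod_{i=1}^N\big(x_iy_i^{\mathsf T},\ t_i+s_i\pr(x_i),\ h_i\big)\ \prod_{j=1}^P\big(w_j,\ \kappa z_j,\ 1\big).
$$
We refer to the first $N$ syllables as \emph{head syllables} and to the last $P$ as \emph{tail syllables}. The same terms apply to the vertices of cells.

\begin{defn}
For $c\in\ZZ$, let $\mathcal C_c$ be the set of all pairs $(s,z)$ such that $z_j$ depends only on $j$ modulo $9$ and
\begin{equation}\label{Eq:code}
z_1+\cdots+z_9=(c,s_1,\ldots,s_N).
\end{equation}
Let $\mathcal R_c$ be the set of all words $R(\iota,s,z)$, where $\iota$ is a type and $(s,z)\in\mathcal C_c$. We define
$$
G_c=F/\ncl{\mathcal R_c}.
$$
\end{defn}

Note that $\mathcal C_c+\mathcal C_{c'}\subseteq\mathcal C_{c+c'}$. The image $\overline R(\iota)$ of $R(\iota,s,z)$ under the projection $F\to B_1\ast B_2$ depends only on $\iota$. Let $\overline{\mathcal R}$ be the set of these images, and let
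$$
\Gamma=(B_1\ast B_2)/\ncl{\overline{\mathcal R}}.
$$

\begin{lem}\label{Lem:pieces}
\leavevmode
\begin{enumerate}
\item[(a)] A repeated block of $\overline{\mathcal R}$ contains no tail syllable. A repeated block of $\mathcal R_c$ contains at most $8$ tail syllables. In particular, both sets satisfy $C(301)$.
\item[(b)] If $|c|$ is large enough, then $\mathcal R_c$ satisfies the hypothesis of Proposition \ref{Prop:walls}.
\end{enumerate}
\end{lem}

\begin{proof}
The matrix $\pm w_j$ determines the sign, the type $\iota$, and the position $j$. This proves the claim about $\overline{\mathcal R}$. Suppose that a block of $R(\iota,s,z)^{\pm1}$ contains $9$ tail syllables. Their indices are consecutive modulo $P$, so they represent all residues modulo $9$. Hence the block also determines $z$, and then $s$ by (\ref{Eq:code}). So it is not repeated. If deleting $k$ syllables leaves only repeated blocks, then $P\le9k$, that is, $k\ge301$.

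For (b), consider a cell $\sigma$ corresponding to $R(\iota,s,z)$. Any $9$ tail vertices with indices consecutive modulo $P$ have the same total weight
$$
\nu=\sum_{j=1}^9(\kappa m+\kappa\|z_j\|_1)\ge\kappa|c|+\kappa\|s\|_1,
$$
and $|\sigma|\ge301\nu$. Let $D$ be the maximum of $\|t\|_1+|h|$ over $(t,h)\in\Sigma$. Since $\|\pr(x_i)\|_1\le\kappa$, the head vertices have total weight at most $N(mn+D)+\kappa\|s\|_1$. This is at most $\nu$ if $|c|\ge mn+D$. By (a), a piece contains at most $10$ tail vertices, its endpoints included. So its weight is at most $3\nu\le0.01|\sigma|$.
\end{proof}

\subsection{Property (T)}

\begin{prop}\label{Prop:T}
The group $G_0$ has property (T).
\end{prop}

\begin{proof}
Since $(0,0)\in\mathcal C_0$, we have
\begin{equation}\label{Eq:rel}
u\,w(f_{u,1},\omega)\cdots w(f_{u,P},\omega)=1
\end{equation}
in $G_0$ for every head $u$ and every $\omega\in\Omega$. Apply this to the heads in which exactly one pair $(t_i,h_i)$ is non-trivial. We see that both copies of $\Sigma$ lie in $\langle B_1,B_2\rangle$, so $G_0=\langle B_1,B_2\rangle$.

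Let $\pi$ be a unitary representation of $G_0$, and let $M_i$ be the $\mu$-average of $\pi$ over $B_i$. By Lemma \ref{Lem:energy}, $0\le M_i\le1$. For a vector $\xi$, put
$$
e(g)=\tfrac12\|\pi(g)\xi-\xi\|^2,\qquad E=\langle(2-M_1-M_2)\xi,\xi\rangle .
$$
The $\mu$-average of $e$ over either $B_i$ is at most $E$, and $e(g_1\cdots g_k)\le k\sum_je(g_j)$.

Let $u=b_1\cdots b_N$, where the $b_i$ are independent, have distribution $\mu$, and are taken alternately from $B_1$ and $B_2$. If all $b_i$ are non-zero, then $u$ is a head. Averaging (\ref{Eq:rel}) over $\omega$ and applying Lemma \ref{Lem:energy}, we obtain $e(u)\le20P^2E$. Since $e$ vanishes on the zero matrix, the remaining outcomes contribute to $\EE\,e(u)$ at most
$$
N\sum_{i=1}^N\EE\,e(b_i)\cdot\mathbb P(b_j=0\text{ for some }j\ne i)\le N^3\mu(0)E\le E.
$$
Thus $\EE\,e(u)\le CE$, where $C=20P^2+1$.

Write $N=2L-1$, so that $L=C+2$. Let $S=M_2^{1/2}M_1M_2^{1/2}$, and take $\xi=M_2^{1/2}\eta$ for an arbitrary vector $\eta$. We have $\EE\,\pi(u)=M_1(M_2M_1)^{L-1}$ and $0\le S\le M_2$. Hence
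\begin{align*}
\EE\,e(u)&=\langle(M_2-S^L)\eta,\eta\rangle\ge\langle(S-S^L)\eta,\eta\rangle,\\
E&=\langle(2M_2-M_2^2-S)\eta,\eta\rangle\le\langle(1-S)\eta,\eta\rangle .
\end{align*}
Therefore $S-S^L\le C(1-S)$. Every point $\lambda\ne1$ of the spectrum of $S$ thus satisfies $\lambda+\lambda^2+\cdots+\lambda^{C+1}\le C$. This inequality fails for $\lambda$ close to $1$, so $1$ is not an accumulation point of the spectrum.

If $\pi$ has almost invariant vectors, then $1$ lies in the spectrum of $S$, and so is an eigenvalue. A corresponding eigenvector is fixed by the positive contractions $M_1$ and $M_2$. Hence it is fixed by $B_1$ and $B_2$, which generate $G_0$.
\end{proof}

\subsection{The bi-Lipschitz bijection}

Let $\overline X$ be the coset complex of $\Gamma$. For a type $\iota=(u,(\e,l))$ and $1\le j\le P$, define $\zeta_j\colon\ZZ^n\to\Lambda$ by
$$
\zeta_j(q)=\big(\e_i\,q_{f_{u,j}(i)+l}\big)_{0\le i\le N}.
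$$
Then
\begin{equation}\label{Eq:act}
\pr(x_iy_i^{\mathsf T}q)=\langle y_i,q\rangle\pr(x_i),\qquad\pr(w_jq)=\kappa\,\zeta_j(q).
\end{equation}
Both $|\langle y_i,q\rangle|$ and $\|\zeta_j(q)\|_1$ are at most $\|q\|_1$. Moreover, every element of $\Lambda$ has a preimage under $\zeta_j$ of the same norm.

Let $\phi$ be a $\ZZ^n$-valued function on the vertices of $\overline X$. Let $\sigma$ be a cell of type $\iota$ with head vertices $v_1,\ldots,v_N$ and tail vertices $v_1',\ldots,v_P'$. The \emph{reading} of $\phi$ on $\sigma$ is the pair $(s,z)$ given by
$$
s_i=\langle y_i,\phi(v_i)\rangle,\qquad z_j=\zeta_j(\phi(v_j')).
$$

\begin{lem}\label{Lem:phi}
For every $c\in\ZZ$, there is a function $\phi$ such that $\|\phi(v)\|_1\le|c|$ for all vertices $v$, and the reading of $\phi$ on every cell belongs to $\mathcal C_c$.
\end{lem}

\begin{proof}
Call a vertex of a cell $\sigma$ of generation $r$ \emph{private} for $\sigma$ if it is a tail vertex of $\sigma$ and lies in no other cell of generation at most $r$. A vertex is private for at most one cell. We set $\phi=0$ at the vertices that are private for no cell. We define $\phi$ at the private vertices by induction on the generation.

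Let $\sigma$ have generation $r$. The function $\phi$ is already defined, with norm at most $|c|$, at all non-private vertices of $\sigma$. We claim the following.
\begin{enumerate}
\item[(+)] The indices of the non-private tail vertices of $\sigma$ are among five consecutive residues modulo $P$.
\item[(++)] The function $\phi$ is non-zero at no more than two non-private vertices of $\sigma$.
\end{enumerate}
Both claims are trivial for $r=0$. Let $r\ge1$, and let $o\in\sigma$ be a vertex lying in all parents of $\sigma$; see Lemma \ref{Lem:gen} (a). Let $J$ be the union of the intersections of $\sigma$ with its parents. By Lemma \ref{Lem:pieces} (a), the intersection of two cells has no tail vertex of either cell in its interior. So $J$ is an arc through $o$ that extends, in each direction, no further than the next tail vertex of $\sigma$. By Lemma \ref{Lem:gen} (b), a non-empty intersection of $\sigma$ with another cell of generation $r$ meets $J$. So it extends no further than the second tail vertex from $o$. This proves (+).

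Suppose that $v\in\sigma$ is not private for $\sigma$ and $\phi(v)\ne0$. Then $v$ is private for a cell $\tau$ of smaller generation, which must be a parent of $\sigma$. Being a tail vertex of $\tau$, it is an endpoint of $\sigma\cap\tau$. It lies in no other parent, while all parents contain $o$. Hence $v$ is an endpoint of $J$. This proves (++).

The values already defined determine $s$, and they determine $z_j$ for at most five indices $j$, which are distinct modulo $9$ by (+). By (++), $\|s\|_1$ and the norms of these $z_j$ sum to at most $2|c|$. Subtracting these $z_j$ from $(c,s)$ therefore leaves an integer vector of norm at most $3|c|$. Write it as a sum of three integer vectors of norm at most $|c|$. Assign them to three of the unused residues modulo $9$, and assign $0$ to the other unused residues.

Extending periodically, we obtain $(s,z)\in\mathcal C_c$ that agrees with the prescribed values and satisfies $\|z_j\|_1\le|c|$ for all $j$. At each private vertex $v'_j$, choose $\phi(v_j')\in\zeta_j^{-1}(z_j)$ of norm $\|z_j\|_1$. These vertices lie in no other cell of generation at most $r$, so the choices for different cells do not interfere.
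\end{proof}

\begin{prop}\label{Prop:bilip}
For every $c\in\ZZ$, there is a bi-Lipschitz bijection $G_0\to G_c$.
\end{prop}

\begin{proof}
Let $g\mapsto\overline g$ denote the natural homomorphism $F\to\Gamma$. Given a $\ZZ^n$-valued function $\phi$ on the vertices of $\overline X$, define $\Phi_\phi\colon F\to F$ as follows. If $g=a_1\cdots a_k$ with $a_j\in A_{i_j}$, put
$$
\Phi_\phi(g)=\alpha_{\phi(v_1)}(a_1)\cdots\alpha_{\phi(v_k)}(a_k),\qquad\text{where }\ v_j=\overline{a_1\cdots a_{j-1}}\,B_{i_j}.
$$
If $i_j=i_{j+1}$, then $v_j=v_{j+1}$. So $\Phi_\phi(g)$ does not depend on the factorization. The automorphisms $\alpha_q$ do not change the $B$-components, and hence do not change the vertices $v_j$. Thus $\Phi_{-\phi}$ is inverse to $\Phi_\phi$. Writing $\phi_g(v)=\phi(\overline gv)$, we have
\begin{equation}\label{Eq:cocycle}
\Phi_\phi(gg')=\Phi_\phi(g)\,\Phi_{\phi_g}(g').
\end{equation}

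Now let $\phi$ be given by Lemma \ref{Lem:phi}, and let $R=R(\iota,s,z)\in\mathcal R_0$. By (\ref{Eq:act}),
$$
\Phi_{\phi_g}(R)=R(\iota,\ s+s',\ z+z'),
$$
where $(s',z')\in\mathcal C_c$ is the reading of $\phi$ on the cell of $\overline X$ corresponding to $\overline g$ and $\overline R(\iota)$. So $\Phi_{\phi_g}(R)\in\mathcal R_c$. Since $R$ is trivial in $\Gamma$, (\ref{Eq:cocycle}) gives
$$
\Phi_\phi(gRg')=\Phi_\phi(g)\,\Phi_{\phi_g}(R)\,\Phi_{\phi_g}(g').
$$
This element equals $\Phi_\phi(gg')$ in $G_c$. Therefore $\Phi_\phi$ descends to a map $G_0\to G_c$. In the same way, $\Phi_{-\phi}$ descends to a map $G_c\to G_0$, and the two maps are mutually inverse.

Fix finite generating sets of $A_1$ and $A_2$. If $a$ is a generator, then $\Phi_{\pm\phi}(ga)=\Phi_{\pm\phi}(g)\,\alpha_q(a)$ for some $q$ with $\|q\|_1\le|c|$. Only finitely many elements $\alpha_q(a)$ arise in this way, so both maps are Lipschitz.
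\end{proof}

\subsection{Proofs of Theorems \ref{main1} and \ref{main2}}

\begin{proof}[Proof of Theorem \ref{main2}]
The given action provides a proper wall structure on $H$, so the construction above applies. Let $G=G_0$ and $G'=G_c$, where $c$ is as in Lemma \ref{Lem:pieces} (b). These groups are finitely generated. By Lemma \ref{Lem:pieces} (a), both contain $A$, so they are infinite and contain $H$. The group $G$ has property (T) by Proposition \ref{Prop:T}, and it is bi-Lipschitz equivalent to $G'$ by Proposition \ref{Prop:bilip}. By Proposition \ref{Prop:walls}, $G'$ has a proper wall structure, and hence acts properly on a CAT(0) cube complex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Take $H=\{1\}$ in the preceding proof. Then $A$ is free abelian, and $|\cdot|$ is the word length with respect to its standard basis. So the metric $d$ of Section \ref{Sec:walls} is a word metric on $G'$. By Proposition \ref{Prop:walls} and Section \ref{Sec:ws}, the orbit maps of the action of $G'$ on the cube complex are quasi-isometric embeddings.
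\end{proof}

\end{document}
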